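\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsfonts,amssymb,amsmath}
\newcommand{\head}[1]{\bigskip\begin{center}{\bf #1}\end{center}}
\newcommand{\stmt}[2]{\medskip\noindent{\bf #1} {\it #2}\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\done}{\hfill$\Box$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\begin{document}

\begin{center}
{\bf ON THE RESIDUAL FINITENESS OF ONE-RELATOR GROUPS\\
AND OF THEIR TWO-GENERATOR SUBGROUPS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textsc{Abstract.} We show that a one-relator group is residually
finite if and only if all of its two-generator subgroups are (Theorem 1). By
work of Wise and of Linton, the case to be settled is that of a relator of
primitivity rank two. The group then has a distinguished two-generator
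one-relator subgroup $P$, which can be computed from the relator. We prove
that if $P$ is residually finite, then all sufficiently deep finite Dehn
fillings along $P$ are virtually special (Theorem 2). Nothing else is assumed
about $P$. We deduce a substitution theorem (Theorem 3), and apply it to the
Baumslag--Solitar/Meskin groups (Theorem 4).

\medskip
\noindent{\it 2020 Mathematics Subject Classification.} Primary 20E26, 20F05;
Secondary 20F65, 20F67.

\medskip
\noindent{\it Key words and phrases.} Residual finiteness, one-relator group,
primitivity rank, picture, Magnus subgroup, Dehn filling, virtually special
group.

\head{1 Introduction}

No general criterion is known for a one-relator group to be residually finite.

The basic negative examples are the Baumslag--Solitar groups
$\langle u,v;u^{-1}v^luv^m\rangle$ $(l,m\ne0)$. These are residually finite
exactly when $|l|=|m|$, $|l|=1$ or $|m|=1$ \cite{BS,Me}. On the positive side,
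Pride \cite{Pr} obtained residual finiteness from a condition on the shape of
the relator, and showed that substituting words of that shape into another
relator preserves residual finiteness. Ascending HNN extensions of finitely
generated free groups are residually finite by \cite{BoS}. Wise \cite{Wi}
proved that one-relator groups with torsion are virtually special, and so
residually finite. This answers the two questions recalled in \cite{Pr}. See
\cite{LN} for a survey.

Later work is organized by Puder's {\it primitivity rank} \cite{Pu}. Let $F$
be the free group on $\mathbf{x}$ and let
$$G=\langle\mathbf{x};w\rangle .$$
The primitivity rank $\pi(w)$ is the least rank of a subgroup of $F$ which
contains $w$ as a non-primitive element ($\infty$ if there is none). If
$\pi(w)$ is $0$ or $\infty$ then $G$ is free, and $\pi(w)=1$ is the torsion
case. If $\pi(w)\ge3$ then $G$ is residually finite by a theorem of Linton
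\cite{Li}.

This leaves $\pi(w)=2$. Here Louder and Wilton \cite[\S6]{LW} show that, among
the rank two subgroups containing $w$ as a non-primitive element, there is
one, $Q$, which contains all the others. It can be computed from $w$, and the
two-generator one-relator group
$$P=Q/\ncl{w}$$
embeds in $G$. They call $P$ the {\it peripheral subgroup}. Two recent
preprints \cite{O1,O2} show that a finitely generated one-relator group with
no Baumslag--Solitar subgroup is hyperbolic and virtually special. They do not
apply when $G$ contains, say, $\Z^2$, and we will not use them.

Louder and Wilton point out that the known pathologies of one-relator groups
arise with two generators. For residual finiteness this suggests:

\medskip
{\bf Question} Is a failure of residual finiteness in a one-relator group
always visible in a two-generator subgroup?

\medskip
We show that it is.

\stmt{Theorem 1}{A one-relator group $G=\langle\mathbf{x};w\rangle$ is
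residually finite if and only if all of its two-generator subgroups are
residually finite. If $\pi(w)=2$, then $G$ is residually finite if and only if
$P$ is.}

So there is an algorithm which, given a one-relator presentation, either
certifies residual finiteness or produces a two-generator one-relator
presentation for which the answer is the same. We do not settle the
two-generator case itself, where $P=G$.

Theorem 1 comes from a stronger statement.

\stmt{Theorem 2}{Suppose that $\mathbf{x}$ is finite, $\pi(w)=2$, and $P$ is
residually finite. Then $P$ has a subgroup $\dot P$ of finite index such that
$G/\ncl{N}$ is hyperbolic and virtually special for every normal subgroup $N$
of finite index in $P$ with $N\le\dot P$. Moreover, $G$ is residually finite,
and every subgroup of finite index in $P$ is separable in $G$.}

Call a subgroup of $F$ {\it maximal of rank two} if it has rank two and lies
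in no other subgroup of rank two. Such a subgroup $M$ is malnormal. Indeed, if
$M\cap gMg^{-1}\ne1$ then $\langle M,g\rangle$ has three generators which
satisfy a non-trivial relation, so it has rank two. The subgroup $Q$ above is
maximal of rank two.

\stmt{Theorem 3 {\rm (Substitution Theorem).}}{Let $U,V\in F$ generate a
subgroup which is maximal of rank two, and let $R(u,v)$ be a non-primitive
word. Then $\langle\mathbf{x};R(U,V)\rangle$ is residually finite if and only
if $\langle u,v;R\rangle$ is.}

This follows at once. If $R$ is trivial or a proper power then both groups are
residually finite. Otherwise $w=R(U,V)$ is not a proper power, by
malnormality. Hence $\pi(w)=2$, $Q=\langle U,V\rangle$ and
$P=\langle u,v;R\rangle$, and Theorem 1 applies. In particular:

\stmt{Theorem 4}{Let $U,V$ be as in Theorem 3 and let $l,m\neq0$. Then
$\langle\mathbf{x};U^{-1}V^lUV^m\rangle$ is residually finite if and only if
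$|l|=|m|$, $|l|=1$ or $|m|=1$. In particular,
$\langle\mathbf{x};[U,V]\rangle$ is residually finite.}

Like Wise and Linton, we argue by induction along a Magnus hierarchy. The new
difficulty is that $P$ may have few finite quotients. In
$\langle u,v;u^{-1}vuv^{-2}\rangle$, for instance, $v$ has odd order in every
finite quotient, and $\langle v\rangle$ is not separable. The first fact
prevents us from meeting the divisibility conditions in Wise's malnormal
special quotient theorem. The second means that the Magnus splitting need not
survive in a filling.

We deal with the first point in \S4, by a combination theorem (Theorem 5)
which needs no divisibility conditions. We deal with the second in \S\S5, 6,
by enlarging the edge groups of the Magnus splitting. The estimates required
are in \S\S2, 3. They also show that $G$ is hyperbolic relative to $P$, as
conjectured in \cite{LW}; we need this as a tool, and include the proof
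(Lemma 5).

\head{2 Words of primitivity rank two}

From now on $\mathbf{x}$ is finite, $w$ is cyclically reduced, and $\pi(w)=2$.
Then $G$ is torsion-free. The two-generator group $P$ is torsion-free and not
free, so it is one-ended by the theorems of Grushko and Stallings. Every
subgroup of $F$ properly containing $Q$ has rank at least three.

Graphs in this section have oriented edges labelled by $\mathbf{x}$, and maps
preserve labels. Let $X$ be the rose on $\mathbf{x}$, let $S$ be the cycle
labelled $w$, and let $\Lambda$ be the Stallings graph of $Q$. We have
immersions $S\to\Lambda\to X$. The first covers every edge of $\Lambda$ at
least twice, since $w$ is not a power of a primitive element of $Q$.

Our first lemma is a version of the stackings of \cite{LWs}; compare
\cite{HeW}.

\stmt{Lemma 1}{The vertices of $\Lambda$ can be linearly ordered so that, for
any two edges with the same label, the initial vertices are in the same order
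as the terminal vertices.}

\pf Consider a factorization $\Lambda\to\Gamma\to X$ into a surjection and an
immersion. We show that the fibres of $\Lambda\to\Gamma$ can be ordered
compatibly with the edges, by downward induction on the number of vertices of
$\Gamma$. If $\pi_1\Gamma=Q$ then $\Gamma=\Lambda$. Otherwise $\pi_1\Gamma$
has rank at least three, so it maps onto $\Z$ with $Q$ in the kernel. Lift
$\Lambda$ to the corresponding cover of $\Gamma$, and let $\Gamma'$ be the
image. The cover has no section, so $\Gamma'$ has more vertices than $\Gamma$.
Order each fibre first by the $\Z$-coordinate, and then by the order already
obtained for $\Gamma'$. Finally take $\Gamma$ to be the image of $\Lambda$ in
$X$. \done

Fix a letter $e$ which occurs in $w$. Lemma 1 orders the edges with any given
label, so we can speak of the {\it top} and {\it bottom} $e$-edges of
$\Lambda$.

A {\it $w$-complex} consists of a finite graph $Y$, a finite covering
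$S_Y\to S$ (not necessarily connected), and a surjection $S_Y\to Y$. We
require that distinct edges of $S_Y$ with the same image in $Y$ have distinct
images in $S$. Each edge of $Y$ thus determines a non-empty set of edges of
$S$, called its {\it type}. The edge is {\it free} if its type has one
element. It is {\it transverse} if two elements of its type have different
images in $\Lambda$. Let $\phi(Y)$ be the number of free edges labelled $e$,
let $\tau(Y)$ be the number of transverse edges, and put
$$\chi(Y)=\#\{\text{vertices of }Y\}-\#\{\text{edges of }Y\}+\deg(S_Y\to S).$$
For example, the union of the $2$-cells of a reduced van Kampen diagram is a
$w$-complex, and $\chi$ is its Euler characteristic.

We use the following case of the one-relator pushout inequality of Louder and
Wilton \cite[\S3]{LW}. {\it If $Y$ is a connected $w$-complex with
$\phi(Y)=0$, and $\Gamma$ is the pushout of the graphs $Y\leftarrow S_Y\to S$,
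then}
$$\chi(Y)\le 2-\operatorname{rank}\pi_1\Gamma. \eqno{(1)}$$

\stmt{Lemma 2}{Let $Y$ be a connected $w$-complex with $\phi(Y)=0$. Then
$\chi(Y)\le0$, and if $\chi(Y)=0$ then $\tau(Y)=0$.}

\pf Fold $\Gamma$ until it immerses in $X$; the inequality (1) remains true.
Put $M=\pi_1\Gamma$, a subgroup of $F$ containing $w$. The map $S\to\Gamma$ is
onto, and it covers each $e$-edge at least twice because $\phi(Y)=0$. As $w$
is not a proper power, $M$ has rank at least two. So $\chi(Y)\le0$.

Suppose that $\chi(Y)=0$, so that $M$ has rank two. It suffices to show that
$M\le Q$, for then $S\to\Lambda$ factors through $\Gamma$ and no edge of $Y$
is transverse. Suppose not. Then $w$ is primitive in $M$, so
$M*_{\langle w\rangle}Q$ is free of rank three. Its image $\langle M,Q\rangle$
has rank at least three, so $M*_{\langle w\rangle}Q\to F$ is injective.

This amalgam is the fundamental group of the double mapping cylinder $Z$ of
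$\Gamma\leftarrow S\to\Lambda$. All three graphs immerse in $X$, so the map
$Z\to X$ makes $Z$ a graph of graphs with injective edge maps. The fibres are
therefore $\pi_1$-injective in $Z$, and so they are forests. But the fibre
over the midpoint of $e$ has a vertex for each $e$-edge of $\Gamma$ or
$\Lambda$, and an edge for each $e$-edge of $S$. All its vertices have valence
at least two, a contradiction. \done

We now make this uniform, following the linear programming idea of \cite{LWu}.

\stmt{Lemma 3}{There are constants $\alpha,\beta>0$ such that
$\tau(Y)+\alpha\chi(Y)\le\beta\phi(Y)$ for every $w$-complex $Y$.}

\pf By a {\it half-type} we mean a non-empty set of edges of $S$ with a common
label, together with a choice of ``initial'' or ``terminal''. It carries the
corresponding half-edges of $S$. A {\it star} is a finite multiset of
half-types in which the two half-edges at each vertex of $S$ are carried
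equally often. Every vertex of a $w$-complex gives a star. The stars are the
non-negative integer solutions of a finite homogeneous linear system. By
Gordan's lemma they are therefore generated under addition by finitely many
non-zero {\it basic} stars.

A {\it plan} is a finite multiset of basic stars in which each set of edges
occurs equally often as an initial and as a terminal half-type. Every plan is
realized by a $w$-complex: take a vertex for each star, pair off the carried
half-edges of $S$ at that vertex, and pair initial with terminal half-types to
form the edges. The numbers $\tau,\phi,\chi$ depend only on the plan, and are
additive. Conversely, given $Y$, write the star of each vertex as a sum of
basic stars. This gives a plan with the same $\tau$ and $\phi$, and with
$\chi$ at least $\chi(Y)$.

By Gordan's lemma again the plans are finitely generated, so we need only
satisfy the inequality for finitely many of them. Choose $\alpha$ larger than
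all their values of $\tau$. Lemma 2, applied to each component, then deals
with those having $\phi=0$. A large $\beta$ deals with the rest. \done

\head{3 Pictures}

For each vertex $v$ of $\Lambda$ let $g_v$ be the label of a path from the
base vertex to $v$. Form a graph $K$ from the Cayley graph of $G$ by adding a
{\it cone point} for each coset $gP$, and an edge $(g,v)$ from $g$ to
$gg_v^{-1}P$ for all $g$ and $v$. Each edge of $\Lambda$, running from $v$ to
$v'$ with label $x$, gives triangles in $K$ with sides $(g,v)$, $(gx,v')$ and
the Cayley edge from $g$ to $gx$.

Suppose that a path in $K$ enters a cone point along $(g,v)$ and leaves along
$(g',v')$. Then some path in $\Lambda$ from $v$ to $v'$ has label equal to
$g^{-1}g'$ in $G$. We say that such a path {\it represents} the passage
through the cone point.

Let $c$ be a simple cycle in $K$. A {\it picture} for $c$ (compare \cite{BP})
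is a disc $D$ containing finitely many disjoint small discs, together with
finitely many disjoint arcs in the remaining surface. The arcs are
transversely oriented and labelled by letters, and we require the following.

(a) Going round $\partial D$ we meet an end of an arc for each Cayley edge of
$c$, with the same label, and an {\it outer disc} for each cone point of $c$.
An outer disc meets $\partial D$ in an interval. The ends of arcs on it are
matched, in order, with the edges of a path in $\Lambda$ representing the
passage of $c$ through the cone point.

(b) The other small discs are {\it inner}. The ends on an inner disc are
matched with the edges of a closed path in $\Lambda$ which is trivial in $P$.

Pictures exist by van Kampen's lemma. Each region of a picture determines an
element of $G$, each arc a Cayley edge, and each small disc a cone point. An
arc is {\it internal} if both its ends lie on small discs.

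Take a picture for $c$ with as few arcs as possible, and discard inner discs
which meet no arc. There are no closed arcs. The paths on the discs are
reduced (cyclically reduced, for inner discs), since two cancelling ends could
be joined up. Furthermore, {\it the two ends of an internal arc are matched
with different edges of $\Lambda$}. To see this, suppose that they are matched
with the same edge. The arc cannot join two distinct outer discs, since these
would determine the same cone point. If it joins an inner disc to another
disc, we can merge the two along the arc. If it joins a disc to itself, it
cuts off a closed subpath which is trivial in $G$, and hence in $P$; we can
then delete the arc and all that it encloses. Both operations reduce the
number of arcs.

If a proper subpath on an inner disc is closed and trivial in $P$, we split
the disc in two, without changing the arcs. When no further splitting is
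possible we call the picture {\it reduced}.

Push the outer discs slightly off $\partial D$. The small discs and internal
arcs then form a planar graph. A component having at least one arc will be
called a {\it cluster}. Give an end of an internal arc the sign $+$ if its
edge of $\Lambda$ is above the edge at the other end, and the sign $-$
otherwise. A {\it corner} of a disc is the stretch between two consecutive
ends of internal arcs. A corner is {\it marked} if these two ends have
different signs, or if it lies in the unbounded face of its cluster. Let
$m(\Delta)$ be the number of marked corners of the disc $\Delta$.

\stmt{Lemma 4}{Consider a reduced picture for a simple cycle with $\phi$ edges
labelled $e$ and $o$ cone points.

{\rm(i)} There are at most $\beta\phi+\alpha o$ internal arcs.

{\rm(ii)} Summing over the discs of any cluster,
$\sum_\Delta(2-m(\Delta))\ge2$.}

\pf (i) We treat each cluster separately. Take a polygon for each disc, with
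one side for each end of an arc and one extra side if the disc is outer. Glue
sides as prescribed by the internal arcs. The result has Euler characteristic
at least $1$.

Replace each inner polygon by a reduced van Kampen diagram over the
$2$-complex obtained by attaching a cell to $\Lambda$ along $w$. This diagram
is a topological disc, because the inner disc cannot be split.

For an outer polygon, choose a finite cover of $\Lambda$ in which its path
lifts to an embedded arc. With the pullback of $S$, this cover is a
$w$-complex with $\chi=0$ and no free edges. Delete the interior and the extra
side of the polygon, and glue in the cover along the arc. This lowers the
Euler characteristic by one.

The ends of each internal arc lie over different edges of $\Lambda$. So we
have built a $w$-complex, in which each internal arc gives a transverse edge.
Its free edges come from arcs running to $\partial D$. Now apply Lemma 3.

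(ii) A corner in a bounded face corresponds to a single vertex of $\Lambda$.
Consecutive corners round the face give different vertices, and these are
ordered in the same way as the two edges at the ends of the intervening arc. A
highest corner and a lowest corner of the face are therefore unmarked. If the
cluster has $d$ discs, $a$ arcs and $b$ bounded faces, it follows that
$\sum m(\Delta)\le2a-2b=2d-2$. \done

\noindent{\bf Remark 1} Suppose that no $e$-arc joins the disc $\Delta$ to
$\partial D$. Then each crossing of the top $e$-edge by the path of $\Delta$
has sign $+$, and each crossing of the bottom $e$-edge has sign $-$. By the
Freiheitssatz for $P$, the path of an inner disc crosses every edge of
$\Lambda$. So if $\Delta$ is inner then $m(\Delta)\ge2$.

\stmt{Lemma 5}{The graph $K$ is fine and hyperbolic. Thus $G$ is hyperbolic
relative to $P$, and $P$ is malnormal.}

\pf Each small disc of a picture gives a fan of triangles about its cone
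point, with one triangle for each end of an arc. By Lemma 4(i), $K$ with its
triangles satisfies a linear isoperimetric inequality. Each edge lies in
boundedly many triangles, so $K$ is fine and hyperbolic
\cite[Proposition 4.9]{Bo}. The group $G$ acts with finitely many orbits of
edges and trivial edge stabilizers, which gives relative hyperbolicity.
Malnormality follows because $G$ is torsion-free. \done

\head{4 Towers and fillings}

This section does not concern one-relator groups. By a {\it pair} we mean a
finitely generated torsion-free group $L$ which is hyperbolic relative to a
finite collection $\mathcal P$ of infinite, finitely generated, residually
finite subgroups. We allow $\mathcal P=\emptyset$ and $\mathcal P=\{L\}$.
Conjugates of members of $\mathcal P$ are {\it peripheral}. A non-trivial
element is {\it loxodromic} if it lies in no peripheral subgroup. We write
$K(L)$ for the coned-off Cayley graph, formed from a finite set which
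generates $L$ together with the members of $\mathcal P$.

A subgroup $M$ is (relatively) {\it quasiconvex} if it acts cocompactly on a
connected, quasi-isometrically embedded subgraph of $K(L)$ \cite{MW}. The
subgraph can be taken to contain any given finite set of vertices. We call $M$
{\it full} if it meets each peripheral subgroup trivially or in finite index.
We call $M$ {\it relatively malnormal} if $M\cap hMh^{-1}$ contains no
loxodromic element when $h\notin M$. In that case $M$ contains the roots of
its loxodromic elements.

The following facts are in \cite{Hr}. A quasiconvex subgroup has finitely many
conjugacy classes of non-trivial intersections with peripheral subgroups, and
is hyperbolic relative to these. Full quasiconvex subgroups are undistorted,
and undistorted subgroups are quasiconvex.

Let $d$ be a loxodromic element which is not a proper power. Adding
$\langle d\rangle$ to $\mathcal P$ gives a pair $L_d$ \cite{Os1}, in which
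quasiconvex subgroups of $L$ remain quasiconvex \cite{MP2}. If $\Pi$ is a
finitely generated, torsion-free, residually finite group containing $d$, then
$$L^+=L*_{\langle d\rangle}\Pi$$
is a pair with peripheral collection $\mathcal P\cup\{\Pi\}$ \cite{Da}. We say
that $\Pi$ has been {\it attached} along $d$. We can take $K(L^+)$ to be a
tree of copies of $K(L_d)$, glued at cone points. A {\it tower} over $L$ is
the result of finitely many successive attachments.

\stmt{Lemma 6}{Let $M$ be quasiconvex in $L$. Let $g_1,\dots,g_r\in L$
$(r\ge0)$ lie in distinct double cosets $Mg_j\langle d\rangle$ and satisfy
$g_jdg_j^{-1}\in M$. Let $M^+\le L^+$ be generated by $M$ and the groups
$g_j\Pi g_j^{-1}$.

{\rm(i)} $M^+$ is the amalgam of $M$ with these groups along the elements
$g_jdg_j^{-1}$, and is quasiconvex in $L^+$.

{\rm(ii)} Suppose that a peripheral subgroup of $L^+$ meets $M^+$
non-trivially. Then, after conjugation by an element of $M^+$, one of the
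following holds: it is peripheral in $L$, and the intersection lies in $M$; it
is some $g_j\Pi g_j^{-1}$; it is $g\Pi g^{-1}$, where $g\in L$ lies in none of
the above double cosets and $M\cap g\langle d\rangle g^{-1}\ne1$.

{\rm(iii)} If $M$ is relatively malnormal in $L$, then $r\le1$ and $M^+$ is
relatively malnormal in $L^+$.}

\pf (i) The Bass--Serre tree of the amalgam maps to that of $L^+$ locally
injectively, hence isomorphically onto a subtree $T$. So the amalgam embeds.
Take a subgraph of $K(L_d)$ witnessing the quasiconvexity of $M$ and
containing the cone points $g_j\langle d\rangle$. The union of its
$M^+$-translates is quasi-isometrically embedded in the tree of copies.

(ii) A non-trivial element of $L$ which is not conjugate into
$\langle d\rangle$ fixes only one vertex of the tree, and this vertex lies in
every subtree invariant under the element. A non-trivial element of $\Pi$
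fixes only the vertex $\Pi$ and some of its neighbours, since
$\langle d\rangle$ is malnormal in $L$. So the peripheral subgroup fixes a
vertex of $T$, or is the stabilizer of a vertex adjacent to $T$. This gives
the three cases.

(iii) Clearly $r\le1$. Let $g\in M^+\cap hM^+h^{-1}$ be loxodromic. If $g$
fixes a vertex, this is a unique translate of the vertex $L$, and it lies in
$T\cap hT$. Multiplying $h$ on each side by elements of $M^+$, we reduce to
the hypothesis on $M$. Otherwise the axis of $g$ lies in $T\cap hT$. Now $M^+$
is transitive on the edges of $T$ and contains their stabilizers, so
$h\in M^+$. \done

A {\it filling} of $L$ is a quotient
$\overline L=L/\ncl{N_O:O\in\mathcal P}$, where each $N_O$ is normal of finite
index in $O$. A statement holds for {\it long} fillings if it holds whenever
the $N_O$ avoid a certain finite set of non-trivial elements. It holds for
{\it deep} fillings if it holds whenever the $N_O$ lie in certain subgroups of
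finite index. A filling is {\it compatible} with a subgroup $M$ if $M$
contains each conjugate of an $N_O$ which it meets non-trivially.

Fix finitely many full quasiconvex subgroups $M$. Deep fillings are long, and
compatible with these subgroups. For long compatible fillings the following
hold.

\medskip
(F1) $\overline L$ is hyperbolic, the groups $O/N_O$ embed in it, and a given
finite subset of $L$ maps injectively \cite{Os2}.

(F2) The image of $M$ is quasiconvex, and is isomorphic to the filling of $M$
by its intersections with the conjugates of the $N_O$. It does not contain the
image of a given element of $L-M$ \cite[\S4]{AGM}, \cite[\S4]{GM1}.

(F3) Suppose that $L$ acts cocompactly on a CAT(0) cube complex, that each
peripheral subgroup fixes a point, and that the subgroups $M$ represent the
pointwise stabilizers of cubes. Then the quotient of the complex by the kernel
of the filling is a CAT(0) cube complex \cite[Corollary 6.6]{GM2}.

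\medskip
We also need the common generalization, due to Groves and Manning, of theorems
of Agol \cite{Ag} and Wise \cite{Wi}.

\medskip
(F4) A hyperbolic group acting cocompactly on a CAT(0) cube complex, with
quasiconvex virtually special cell stabilizers, is virtually special
\cite[Theorem D]{GM2}.

\medskip
A virtually special hyperbolic group is residually finite, and its quasiconvex
subgroups are virtually special \cite{HaW}.

Call a pair {\it fillable} if its deep fillings are virtually special, and
{\it stably fillable} if every tower over it is fillable. Our aim in this
section is:

\stmt{Theorem 5}{Let the pair $L$ be the fundamental group of a finite graph
of groups, with each peripheral subgroup conjugate into a vertex group.
Suppose that the vertex and edge groups are full and quasiconvex in $L$, and
that each edge group is relatively malnormal in the adjacent vertex groups. If
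the vertex groups are stably fillable, then so is $L$.}

For a function $f$ from the vertices of $K(L)$ to $\Z/2$, let $\partial f$ be
the set of edges at whose ends $f$ takes different values. We call $f$ a
{\it wall}, with group $C$, if $C$ is a full quasiconvex subgroup which
preserves $f$ and has finitely many orbits in $\partial f$. This does not
depend on the generating set.

The wall {\it avoids} $g\ne1$ if no conjugate of a non-trivial power of $g$
lies in $C$. In that case, for any $h\in L$ and any finite path $\gamma$, only
finitely many of the paths $hg^i\gamma$ meet $\partial f$. So $f(hg^i)$ has
limits as $i\to\infty$ and as $i\to-\infty$. If they differ, we say that the
coset $h\langle g\rangle$, and also the element $g$, {\it crosses} $f$.
Whether an element crosses $f$ is unchanged on passing to conjugates, powers
or roots.

The next lemma joins translates of a wall in pairs along the cosets of
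$\langle d\rangle$. It is modelled on Wise's construction of walls in small
cancellation quotients \cite{Wi}, and the ping-pong argument is like that of
\cite{MP1}.

\stmt{Lemma 7}{Let $f$ be a wall of $L$ avoiding a finite set $D$ of
loxodromic elements, and let $d\in D$ not be a proper power. Then $L_d$ has a
wall $f'$ avoiding $D$ with the following properties.

{\rm(i)} The value of $f'$ at a cone point $h\langle d\rangle$ is its value at
all but finitely many elements of that coset.

{\rm(ii)} If $g\in D$ is loxodromic in $L_d$ and crosses $f$, then it crosses
$f'$.

{\rm(iii)} If $d$ crosses $f$, then each cone point $h\langle d\rangle$ is
separated from each other vertex of $K(L_d)$ by some translate of $f'$.}

\pf We may assume that the elements of $D$ are not proper powers, generate
non-conjugate subgroups, and belong to the generating set. A coset
$h\langle g\rangle$ $(g\in D)$ will be called a {\it line}. Coning off all the
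lines gives a fine hyperbolic graph $K^*$. We identify a line with its cone
point, and number its elements by $\Z$.

For a line $p$ and a vertex $y\ne p$, let $\pr_p(y)\subset\Z$ be the set of
neighbours of $p$ on geodesics from $y$ to $p$. By bounded coset penetration,
there is a $\delta$ such that $\pr_p(y)\cup\pr_p(z)$ has diameter at most
$\delta$ whenever some geodesic from $y$ to $z$ misses $p$.

Let $C$ be the group of $f$. Let $Y$ consist of the ends of the edges of
$\partial f$, together with the lines through these ends. This set has
finitely many $C$-orbits. Let $p_1,\dots,p_m\in Y$ represent the orbits of
cosets of $\langle d\rangle$ which cross $f$. If $m=0$ we just extend $f$ by
the rule (i), so assume that $m\ge1$.

Choose a connected, $C$-cocompact, quasi-isometrically embedded subgraph $Z$
of $K^*$ containing $Y$. Since $f$ avoids $d$, the graph $Z$ has only finitely
many edges at $p_i$. Comparing geodesics of $Z$ with those of $K^*$, bounded
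coset penetration shows that the sets $\pr_{p_i}(Y-p_i)$ are finite. Let
$\rho$ bound their diameters. Fix $n>\rho+\delta+2$, and let $k_i$ be the
element of the stabilizer of $p_i$ which shifts $p_i$ by $n$.

Let $T$ be the Bass--Serre tree of the abstract free product
$C*\langle k_1\rangle*\dots*\langle k_m\rangle$. To a vertex $xC$ we assign
the {\it sheet} $xY$, and to a vertex $x\langle k_i\rangle$ the {\it hinge}
$xp_i$. The hinges adjacent to one sheet are distinct lines in that sheet. Two
sheets adjacent to a hinge $p$ have projections to $p$ more than $\delta$
apart. We claim that if $p,Y_1,q,Y_2,\dots,Y_j$ is a reduced path in $T$
starting at a hinge, then
$$\pr_p(Y_j-p)\subset\pr_p(Y_1-p),\quad\text{and}\quad p\notin Y_j
\text{ if }j\ge2. \eqno{(2)}$$
Indeed, for $j\geq2$ we have $\pr_q(Y_j-q)\subset\pr_q(Y_2-q)$ by induction,
whereas $p\in Y_1-q$. So $p\notin Y_j$, and every geodesic from $Y_j$ to $p$
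passes through $q\in Y_1-p$. This proves (2).

It follows that a geodesic between points of two sheets passes through all the
intervening hinges. In particular, distinct sheets can meet only in a hinge
adjacent to both, and the free product embeds in $L$.

Put
$$C'=\langle C,\ k_1Ck_1^{-1},\ k_2k_1^{-1},\dots,k_mk_1^{-1}\rangle ,$$
and let $T'$ be the union of the $C'$-translates of the segments from $C$ to
$k_iC$ in $T$. The group $C'$ is the fundamental group of a graph of groups
consisting of two copies of $C$ joined by $m$ paths of length two, and this
immerses in the graph of groups of the free product. So $T'$ is a subtree. It
contains every hinge adjacent to one of its sheets, and exactly two sheets at
each of its hinges. Let $Y'$ be the union of the sheets of $T'$.

By the description of geodesics above, the union of the corresponding
translates of $Z$ is quasi-isometrically embedded in $K^*$. For the same
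reason, a non-trivial subgroup of $C'$ fixing a cone point of $K^*$ has
bounded orbits in $T'$, and so lies in the stabilizer $xCx^{-1}\le C'$ of a
sheet. Thus $C'$ is full and quasiconvex for the peripheral structure of
$K^*$, and it meets the stabilizers of lines trivially. Being undistorted, it
is full and quasiconvex in $L_d$.

Define $f'$ on $K(L)$ by
$$f'(y)=\sum_{xC\in T'}\bigl(f(x^{-1}y)-f(x^{-1})\bigr).$$
The sets $x\,\partial f$ are disjoint, so the sum is finite, and $\partial f'$
is their union. A subgroup of index at most two in $C'$ therefore preserves
$f'$. A line crosses $f'$ exactly when it crosses an odd number of the
translates $xf$, and a line crossing $xf$ lies in the sheet $xY$. A coset of
$\langle d\rangle$ crosses two of these translates if it is a hinge of $T'$,
and none otherwise. So we can extend $f'$ to $K(L_d)$ by the rule (i). This
adds finitely many orbits of edges to $\partial f'$, so $f'$ is a wall. Any
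other line lies in at most one sheet, which gives (ii).

For (iii), put $p=p_1$, numbered so that $\pr_p(Y-p)\subset[0,\rho]$. By (2),
$$\pr_p(Y'-p)\subset[0,\rho]\cup[n,n+\rho].$$
Along $p$, the function $f'$ changes an odd number of times in each of these
two intervals, and nowhere else. So on the interval $(\rho,n)$ it differs from
$f'(p)$. Let $q\ne p$ be a vertex. After translating $q$ by an element of the
stabilizer of $p$, we have $\pr_p(q)\subset(\rho,n)$. A geodesic of $K^*$ from
$q$ to $p$ then meets $Y'$ only at $p$. Now $f'$ is constant on each line
outside $Y'$, and on each edge of $K(L)$ with an end outside $Y'$. So $f'(q)$
is the value of $f'$ on $(\rho,n)$, and $f'(q)\ne f'(p)$. \done

\stmt{Lemma 8}{Let $L$ be fillable, and let $L^+=L*_{\langle d\rangle}\Pi$ be
an attachment. If $L$ has a wall which avoids $d$ and is crossed by $d$, then
$L^+$ is fillable.}

\pf Take $f'$ from Lemma 7. Let $\mathcal X$ be the CAT(0) cube complex dual
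to the partitions of $L$ given by the translates of $f'$. The stabilizer of
the partition given by $f'$ contains the group of $f'$ with finite index. So
hyperplane stabilizers are full and quasiconvex in $L_d$, and they meet
conjugates of $\langle d\rangle$ trivially. Each edge of $K(L_d)$ lies in
boundedly many translates of $\partial f'$. Hence each peripheral subgroup $O$
of $L_d$ has bounded orbits in $\mathcal X$.

By \cite[Theorem 7.12]{HrW}, $\mathcal X$ is covered by the translates of a
compact set and of one subcomplex for each member $O$ of the peripheral
collection. This subcomplex is dual to the partitions both of whose sides meet
some bounded neighbourhood of $O$ in an infinite set. For such a partition,
the corresponding translate of $\partial f'$ has infinitely many edges in an
$O$-cocompact subgraph. Its stabilizer therefore meets $O$ non-trivially, and
so in finite index. There are only finitely many such partitions. Thus the
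action is cocompact (compare \cite[Proposition 2.5]{EG}). In particular each
$O$ fixes a point, and a subgroup of finite index in $O$ fixes a vertex $y_O$.

Full quasiconvex subgroups are strongly quasiconvex, and strongly quasiconvex
subgroups are undistorted \cite{Tr}. For a cocompact action, strong
quasiconvexity passes from hyperplane stabilizers to cell stabilizers
\cite[Theorem 3.26]{GM2}. So the stabilizer $M$ of any cube is quasiconvex.

Suppose that $1\ne g\in M\cap O$. A power of $g$ preserves each of the
finitely many hyperplanes separating $y_O$ from a vertex of the cube.
Hyperplane stabilizers are full, so a subgroup of finite index in $O$ fixes
$y_O$ and preserves each of these hyperplanes. It then fixes the cube. Hence
$M$ is full.

Now let $O$ be the stabilizer of a cone point $p=h\langle d\rangle$. By Lemma
7(i), we may take $y_O$ to be the vertex which chooses the side containing $p$
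in each partition. In this case there can be no separating hyperplanes, so the
cube is the vertex $y_O$. By Lemma 7(iii) its stabilizer is $O$. So each cell
stabilizer either is conjugate to $\langle d\rangle$, or meets all conjugates
of $\langle d\rangle$ trivially.

Let $\overline L$ be a deep filling of $L$, let $\nu$ be {\it any}
sufficiently large integer, and put $\widetilde L=\overline L/\ncl{d^\nu}$.
This is a long filling of $L_d$, and by the last paragraph it is compatible
with the cell stabilizers. By (F1)--(F3), $\widetilde L$ is hyperbolic and
acts cocompactly on a CAT(0) cube complex with quasiconvex cell stabilizers.
By (F2), applied both to $L_d$ and to $L$, each of these is finite or is
isomorphic to a quasiconvex subgroup of $\overline L$. So $\widetilde L$ is
virtually special by (F4).

Since $\Pi$ is residually finite, a deep filling of $L^+$ has the form
$\widetilde L*_{\Z/\nu}\overline\Pi$, with $\overline\Pi$ finite and $\nu$
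large. It is virtually special by (F4). \done

\noindent{\bf Proof of Theorem 5.} Let $T$ be the Bass--Serre tree. By (F2), a
deep filling of $L$ is the fundamental group of the graph of filled vertex and
edge groups, and these are quasiconvex. So $L$ is fillable by (F4).

Now let $L=L_0\le\dots\le L_n$ be a tower, with
$L_j=L_{j-1}*_{\langle d_j\rangle}\Pi_j$. We use induction on $n$, for all $L$
at once.

{\it Case 1. Some $d_j$ is conjugate into a vertex group of $L$.} Conjugating,
we may assume that $d=d_j$ lies in that vertex group. We can then attach
$\Pi=\Pi_j$ first. Indeed, no earlier $d_i$ is conjugate into
$\langle d\rangle$, so each remains loxodromic and not a proper power. It
suffices to show that $L^+=L*_{\langle d\rangle}\Pi$ satisfies the hypotheses
of the theorem.

By relative malnormality, $d$ and its non-trivial powers fix the same subtree
of $T$. Let $M$ be a vertex or edge group. It contains finitely many
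$M$-conjugacy classes of conjugates of $\langle d\rangle$. Form $M^+$ as in
Lemma 6, using all these classes. Then $M^+$ is a tower over $M$, and it is
full and quasiconvex in $L^+$ by Lemma 6(i),(ii).

The groups $M^+$ form a graph of groups. Its fundamental group is $L^+$,
because the copies of $\Pi$ are identified with one another along the
connected fixed set of $d$. The new vertex groups are stably fillable. The new
edge groups are relatively malnormal in them, by repeated use of Lemma 6(iii).

{\it Case 2. No $d_j$ is conjugate into a vertex group of $L$.} Call an
element of $L_j$ {\it generic} if it is loxodromic and not conjugate into a
vertex group of $L$. By Lemma 8 it suffices to prove the following.

\smallskip
{\it If $D$ is a finite set of generic elements of $L_j$ and $g\in D$, then
$L_j$ has a wall which avoids $D$ and is crossed by $g$.}
\smallskip

For $j=0$, map the vertices of $K(L)$ equivariantly to vertices of $T$. Choose
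an edge on the axis of $g$, and pull back the indicator function of one of its
two sides. This is a wall whose group is the stabilizer of the edge.

For $j\geq1$, we may assume that each element of $D$ either lies in $L_{j-1}$
or is hyperbolic in the Bass--Serre tree of the last attachment. Let $D_0$
consist of $d_j$ and the elements of the first kind. By induction $L_{j-1}$
has a wall avoiding $D_0$ which is crossed by $g$ if $g\in D_0$, and by $d_j$
otherwise. Apply Lemma 7, with $d=d_j$, to get $f'$. The tree of copies
$K(L_j)$ retracts onto its base copy, each branch going to the cone point
where it is attached. Composing any translate of $f'$ with this retraction
gives a wall of $L_j$ avoiding $D$, by Lemma 6.

If $g\in D_0$, then $g$ crosses this wall by Lemma 7(ii). Otherwise we may
assume that the axis of $g$ passes through the base copy. It enters at a cone
point $p$ of $\langle d_j\rangle$ and leaves at another, $q$. By Lemma 7(iii)
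we can choose the translate to separate $p$ from $q$, and then $g$ crosses the
wall. \done

\head{5 Magnus subgroups}

We return to $G$, and assume from now on that $P$ is residually finite. By
Lemma 5, $G$ is a pair. Let $\mathbf{y}\subset\mathbf{x}$ omit $e$ and contain
all the other letters occurring in $w$. By the Freiheitssatz, $\mathbf y$
freely generates a subgroup $A$ of $G$.

Since $\Lambda$ has rank two, at most two of its simple cycles miss all the
$e$-edges. Call these the {\it $A$-cycles}. If there are two, then they are
disjoint and $\Lambda$ consists of these cycles and an arc joining them.

On each $A$-cycle choose a vertex $v$, and let $u_v\in A$ be the label of the
cycle read from $v$. Choose a {\it proper} subgroup $\Pi_v$ of finite index in
$g_v^{-1}Pg_v$ with $u_v\in\Pi_v$. This is possible because $P$ has a
non-cyclic finite quotient: it is residually finite, and is either non-abelian
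or $\Z^2$. Put
$$\hat A=\langle A,\ \Pi_v\ (\text{all }v)\rangle .$$

The complement of a simple cycle in $\Lambda$ is either an arc, or a second
cycle with a (possibly trivial) stalk. This gives two observations about a
reduced path which joins chosen vertices and does not stay in an $A$-cycle.

(A) The path crosses every $e$-edge.

(B) Suppose that the path is closed and represents an element of $\Pi_v$.
Then, for any two distinct $e$-edges, the crossings of the first do not all
precede the crossings of the second.

For (B), note that the path cannot cross the arc, or go round the second
cycle, just once. If it did, then it would generate $\pi_1(\Lambda,v)$
together with $u_v$, whereas $\Pi_v$ is proper. So the path makes at least two
excursions from the $A$-cycle, or else it goes up the stalk, at least twice
round the second cycle, and back. In each case (B) is clear.

Let $\mathcal T$ be the graph whose vertices are the cosets $gA$ and the cone
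points of $K$. It has an edge $g\langle u_v\rangle$ joining $gA$ to
$gg_v^{-1}P$ for each chosen $v$.

\stmt{Lemma 9}{$\mathcal T$ is a forest.}

\pf A simple circuit in $\mathcal T$ gives a simple cycle in $K$ with no
$e$-edges. Take a reduced picture for it. The path on an outer disc cannot
stay in an $A$-cycle, since the circuit does not backtrack. So (A) applies to
it, and all its $e$-arcs are internal. By Remark 1, each outer disc has a
change of sign as well as the marked corner facing $\partial D$. Thus there is
a cluster, and $m(\Delta)\ge2$ for every disc. This contradicts Lemma 4(ii).
\done

\stmt{Lemma 10}{The group $\hat A$ is the amalgam of $A$ with the groups
$\Pi_v$ along the elements $u_v$. It is quasiconvex and relatively malnormal
in $G$. Its non-trivial intersections with peripheral subgroups are the
$\hat A$-conjugates of the $\Pi_v$; in particular, it is full.}

\pf The Bass--Serre tree of the amalgam maps to $\mathcal T$ locally
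injectively, so it embeds by Lemma 9. This gives the first statement. As $Q$
is malnormal in $F$, the subgroups $\langle u_v\rangle$ are maximal cyclic and
non-conjugate in $A$. So $\hat A$ is a tower over the free group $A$.

Let $K_A\subset K$ consist of the $\mathbf y$-edges and the edges $(g,v)$ at
the elements $g\in\hat A$, where $v$ runs over the chosen vertices. This is a
copy of the coned-off Cayley graph of the tower $\hat A$. If $h\notin\hat A$,
then $K_A$ and $hK_A$ share at most one vertex, since the corresponding
subtrees of $\mathcal T$ share no coset of $A$.

Call a simple path in a translate of $K_A$ {\it taut} if each of its passages
through a cone point changes the coset of $A$. Any two vertices of $K_A$ are
joined by a taut path. We claim:

\smallskip
$(*)$ {\it Let a simple cycle in $K$ consist of $\ell\ge1$ edges together with
one or two disjoint taut paths. Then the ends of each taut path are at
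distance $O(\ell)$ in its translate of $K_A$.}
\smallskip

Take a reduced picture. Call a disc {\it bad} if an $e$-arc joins it to
$\partial D$, or if it is an outer disc whose cone point is not interior to a
taut path. There are at most $2\ell$ bad discs. Every other inner disc has
$m(\Delta)\ge2$. Every other outer disc lies in a cluster by (A), and has
$m(\Delta)\ge3$ by (B) and Remark 1. So by Lemma 4(ii) at most $4\ell$ outer
discs are not bad. By Lemma 4(i) there are then $O(\ell)$ internal arcs.

The cycle is simple, so no arc has both ends on $\partial D$. The arcs which
start on the taut paths therefore end on small discs. They fall into maximal
runs of consecutive ends. Each run is terminated by an internal arc, by an arc
going to one of the $\ell$ edges, or by the end of an outer disc. So there are
$O(\ell)$ runs.

Each run gives a subpath of a taut path whose label can be read in $\Lambda$
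without crossing an $e$-edge. Such a subpath either has bounded length, or
stays within a bounded distance of a single cone point in the translate of
$K_A$. So each taut path is covered by $O(\ell)$ passages through cone points
and $O(\ell)$ sets of bounded diameter. This proves $(*)$.

Now take a geodesic of $K$ with ends in $K_A$. Apply $(*)$ to each piece which
leaves $K_A$, closed up by a taut path. We find that $K_A$ is
quasi-isometrically embedded, so $\hat A$ is quasiconvex.

A non-trivial element of $\hat A$ fixing a cone point of $K$ has bounded
orbits in $K_A$, and so fixes a cone point of $K_A$. The two cone points
coincide, by malnormality of $P$. This identifies the intersections with
peripheral subgroups.

Finally, suppose that $h\notin\hat A$ and that $g\in\hat A\cap h\hat Ah^{-1}$
is loxodromic. Then $g$ preserves $K_A$ and $hK_A$ and fixes no vertex, so
these subgraphs are disjoint. Let $\gamma$ be a shortest path between them.
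For large $n$, the paths $\gamma$ and $g^n\gamma$ form a simple cycle with two
taut paths. By $(*)$ the distance from $\gamma$ to $g^n\gamma$ is bounded,
which is impossible. \done

\head{6 A construction}

Suppose that $Q\ne F$, so that $F$ has rank at least three. As in \cite{Li},
we use a Magnus splitting which keeps $Q$ in the vertex group.

Choose a basis $t,x_1,\dots,x_r$ of $F$ such that $Q$ lies in the kernel of
the homomorphism $\theta$ given by $t\mapsto1$, $x_i\mapsto0$. We also regard
$\theta$ as a homomorphism $G\to\Z$. Put $x_{i,j}=t^jx_it^{-j}$. After
conjugating and renumbering, $w$ is a cyclically reduced word in these
letters, and the least and greatest $j$ for which $x_{1,j}$ occurs are $0$ and
$k$. Choose $s$ so that $|j|<s$ whenever $x_{i,j}$ occurs. Let $F_1$ be the
free group on
$$x_{1,j}\ (0\le j\le k),\qquad x_{i,j}\ (i\ge2,\ |j|\le s),$$
and let $H=F_1/\ncl{w}$. Since $w$ crosses every edge of the Stallings graph
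of $Q$, we have $Q\le F_1$. So $H$ also has peripheral subgroup $P$. We have
the usual splitting
$$G=\langle H,t;\ tAt^{-1}=B\rangle ,$$
where $A$ omits $x_{1,k}$ and the $x_{i,s}$, and $B$ omits $x_{1,0}$ and the
$x_{i,-s}$ $(i\geq2)$. Both are subgroups of $H$ of the kind studied in \S5,
so we have $\hat A,\hat B\le H$.

We will enlarge the edge groups until they are full. The next lemma keeps the
process under control. We write $b_i$ for rational Betti numbers.

\stmt{Lemma 11}{Let $M_1,M_2$ be non-trivial finitely generated subgroups of
$\ker\theta\le G$, and let $b$ be an integer. Then there is a bound on
$|\theta(g)|$ for all $g\in G$ for which some finitely presented
$J\le\ker\theta$ has the following properties:

{\rm(i)} $J$ contains $M_1$ and $gM_2g^{-1}$, and $b_1(J)-b_2(J)\le b$;

{\rm(ii)} whenever $J$ acts on a tree with trivial edge stabilizers, and $M_1$
and $gM_2g^{-1}$ each fix a vertex, $J$ fixes a vertex.}

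\pf We use \S2, for the presentation of $G$ on $t,x_1,\dots,x_r$. Fix finite
labelled graphs $R_1,R_2$ whose fundamental groups map onto $M_1,M_2$. Join
them by a path labelled $g$, add loops for generators of $J$, and glue on van
Kampen diagrams for finitely many relators. Then fold edges and identify
coincident $2$-cells. We get a finite complex with fundamental group $J$,
immersed in the presentation complex of $G$. Collapse $2$-cells through free
edges until all free edges lie in the images $R_1',R_2'$ of $R_1,R_2$.

Divide the edges and $2$-cells into {\it blocks}, using the smallest
equivalence relation which puts each $2$-cell with its edges and keeps each
$R_i'$ together. The closures of distinct blocks meet only in vertices, so
they give a splitting of $J$ with trivial edge groups. By (ii), $R_1'$ and
$R_2'$ lie in one block, whose closure has fundamental group $J$. By (i), this
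closure has Euler characteristic at least $1-b$.

If the block has $2$-cells, their union $Y$ is a $w$-complex with
$\chi(Y)\ge1-b$. Also $\phi(Y)$ is at most the number of edges of $R_1$ and
$R_2$. So $\tau(Y)$ is bounded, by Lemma 3.

As $J\le\ker\theta$, the map $\theta$ gives each vertex of the complex a
height. The base vertices of $R_1'$ and $R_2'$ differ in height by
$\theta(g)$. Give each $2$-cell the height of its base vertex. The heights of
two cells sharing an edge differ by at most $|w|$. They are equal if the edge
is not transverse, because $\theta(Q)=0$. Now $R_1'$ and $R_2'$ either share
an edge, or are joined by a chain of $2$-cells meeting along distinct edges.
The bound on $\tau(Y)$ therefore bounds $|\theta(g)|$. \done

\stmt{Lemma 12}{There is a splitting $G=\langle L,t;\ tEt^{-1}=E'\rangle$ in
which $L$ is a tower over $H$, and $E,E'$ are relatively malnormal in $L$. The
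subgroups $L$ and $E$ are full and quasiconvex in $G$, and the peripheral
structure induced on $L$ is that of the tower.}

\pf We start with $(L,E,E')=(H,A,B)$. At every stage $L\le\ker\theta$ will be
a tower over $H$ whose peripheral subgroups have finite index in peripheral
subgroups of $G$.

{\it The move.} Suppose that $L$ contains an amalgam
$E^+=E*_{\langle d\rangle}\Pi$, where $d\neq1$ and $\Pi$ has finite index in a
peripheral subgroup of $G$. Put $d'=tdt^{-1}$ and $\Pi'=t\Pi t^{-1}$. By
Tietze transformations, $G$ is an HNN extension of
$$L^+=L*_{E'}tE^+t^{-1}=L*_{\langle d'\rangle}\Pi'$$
with associated subgroups $E^+$ and $E'*_{\langle d'\rangle}\Pi'$.

Let $O$ be the peripheral subgroup of $G$ containing $\Pi'$. Then
$L\cap O=\langle d'\rangle$, since otherwise $\Pi'$ would have infinite index
in the subgroup $(L\cap O)*_{\langle d'\rangle}\Pi'$ of $O$. As $O$ is
malnormal and the peripheral subgroups of $L$ are not cyclic, $d'$ is
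loxodromic in $L$ and is not a proper power there. So $L^+$ is again a tower.
There is a symmetrical move which starts by enlarging $E'$.

{\it The sequence of moves.} Write the current tower as
$H=L_0\le\dots\le L_n=L$, with $L_i=L_{i-1}*_{\langle d_i\rangle}\Pi_i$. By a
{\it subtower} over $E_0\le H$ we mean the last term of a sequence
$E_0,\dots,E_n$ such that, for each $i$, either $E_i=E_{i-1}$ or
$$E_i=\langle E_{i-1},g\Pi_ig^{-1}\rangle,\quad\text{where } g\in L_{i-1}
\text{ and } gd_ig^{-1}\in E_{i-1}.$$
In the second case we say that the subtower {\it uses} $\Pi_i$. By Lemmas 6
and 10, a subtower over $\hat A$ or $\hat B$ is the evident iterated amalgam,
and is quasiconvex and relatively malnormal in $L$.

First enlarge $E=A$ to $\hat A$, by at most two moves. Now $E'$ is a subtower
over $B$. Enlarge it to the subtower over $\hat B$ with the same attached
groups, by at most two more moves. After this, $E$ and $E'$ are subtowers over
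$\hat A$ and $\hat B$.

Suppose that $E$, say, is not full in $L$. By Lemma 6(ii), Lemma 10 and
relative malnormality, there is an $i$ such that $E$ does not use $\Pi_i$,
although $gd_ig^{-1}\in E_{i-1}$ for some $g\in L_{i-1}$. Attach
$g\Pi_ig^{-1}$ at step $i$, keeping all the later attachments. The result is a
subtower equal to
$$E*_{\langle gd_ig^{-1}\rangle}g\Pi_ig^{-1},$$
so we can make a move. After it, both edge groups are again subtowers over
$\hat A$ and $\hat B$.

{\it The process stops.} Each $\Pi_i$ is used by one of $E,E'$ when it is
created. So it gives rise to at most one later move, which conjugates it in
the same direction as the move that created it. The $\Pi_i$ thus form at most
four chains. The $j$th term of a chain is $g\Pi_vg^{-1}$, where
$|\theta(g)|=j$ and $\Pi_v$ is one of the groups defining $\hat A$ or
$\hat B$.

Apply Lemma 11 with $M_1=H$, $M_2=\Pi_v$ and $J=L$. The group $L$ has a finite
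$2$-dimensional classifying space. Its Euler characteristic is that of $H$,
since $P$ has Euler characteristic zero. This gives (i). For (ii), each
$\Pi_i$ is one-ended and so fixes a vertex. It shares $d_i$ with $L_{i-1}$, so
inductively this is the vertex fixed by $H$. Hence the chains are finite, and
we reach a splitting in which $E$ and $E'$ are full in $L$.

{\it The final splitting is acylindrical.} Let $x\ne1$ fix a path in the
Bass--Serre tree, and give the vertex $gL$ the height $\theta(g)$.

Suppose that $x$ is loxodromic in $G$. By relative malnormality, it fixes at
most one upward and one downward edge at each vertex. So we may take the ends
of the path to be $L$ and $gL$, and its length is $|\theta(g)|$. The group
$J=\langle L,gLg^{-1}\rangle$ is finitely presented, because one-relator
groups are coherent \cite{JL}. It has a bounded number of generators, and
$L\cap gLg^{-1}\ne1$. So Lemma 11, with $M_1=M_2=L$, bounds the length.

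Otherwise we may assume that $x\in P$, so that $x$ fixes the vertex $L$. The
non-trivial intersections of $E$ with peripheral subgroups of $L$ are the
$E$-conjugates of the groups amalgamated onto $A$ in forming $E$. The same
holds for $E'$ and $B$, and by construction $t$ conjugates the one family to
the other. Working outwards from $L$, it follows that the group of each vertex
fixed by $x$ has a peripheral subgroup containing $x$. This subgroup has
finite index in $P$.

There are finitely many $G$-orbits of pairs consisting of a vertex and a
peripheral subgroup of its group. Since $P$ is malnormal, the vertices fixed
by non-trivial elements of $P$ form finitely many $P$-orbits. They therefore
lie within a bounded distance of $L$. This proves acylindricity. It also shows
that $L$ and $E$ are full in $G$, and that the induced peripheral structure on
$L$ is that of the tower.

We now have an acylindrical graph of relatively hyperbolic groups whose edge
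groups are full and quasiconvex in the vertex groups. Dahmani's combination
theorem \cite[Theorem 0.1(1)]{Da} applies, and by the above its peripheral
subgroups are the conjugates of $P$. The boundary of $G$ constructed in
\cite[\S\S2, 3]{Da} contains the boundary of $L$ as an equivariantly embedded
subset. So $L$ acts geometrically finitely on its limit set, that is, $L$ is
quasiconvex in $G$. Hence so is $E$. \done

\head{7 Proof of Theorems 1 and 2}

Assume that $\mathbf{x}$ is finite, $\pi(w)=2$, and $P$ is residually finite.
We show that $G$ is stably fillable.

By Takahasi's theorem (see \cite{MVW}), there are only finitely many subgroups
$J$ with $Q\le J\le F$ such that $Q$ lies in no proper free factor of $J$. We
use induction on their number.

Write $F=F'*F''$, where $F'$ is the smallest free factor containing $Q$. Then
$G=G'*F''$, where $G'=F'/\ncl{w}$. By Theorem 5, with trivial edge groups, it
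suffices to treat $G'$. So we may assume that $F$ is itself one of the
subgroups $J$.

If $F=Q$ then $G=P$. There are no loxodromic elements and all fillings are
finite, so $G$ is stably fillable.

If $F\ne Q$, we use \S6. The subgroup $F_1$ contains $Q$ and is proper in $F$,
so it contains fewer of the subgroups $J$. By induction $H$ is stably
fillable, and hence so is the tower $L$ of Lemma 12. By that lemma and Theorem
5, $G$ is stably fillable.

In particular $G$ is fillable, which is the first assertion of Theorem 2. By
(F1), any non-trivial element of $G$ survives in a deep filling. This filling
is residually finite, so $G$ is residually finite. A subgroup of finite index
in $P$ is full and quasiconvex, and has finite image in every filling. So it
is separable, by (F2). This proves Theorem 2.

For Theorem 1, note that residual finiteness passes to subgroups. For the
converse we may assume that $\mathbf x$ is finite, since letters not occurring
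in $w$ contribute only a free factor which is free. If $\pi(w)\ne2$, then $G$
is free or is residually finite by \cite{Wi} or \cite{Li}. If $\pi(w)=2$, then
$P$ is a two-generator subgroup of $G$, and Theorem 2 applies.

\end{document}
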